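\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}{Problem}

\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\bangle}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{On the Brunn--Minkowski inequality for chord integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Brunn--Minkowski inequality, and uniqueness in the chord Minkowski problem, for chord integrals of order $0<q\leq n+3$ of convex bodies in $\RR^n$. This range contains all fractional perimeters and all singular Riesz energies. Both statements fail for $q\geq n+4$.
\end{abstract}

\maketitle

\section{Introduction}
Let $K\subset\RR^n$, $n\geq2$, be a convex body, that is, a compact convex set with non-empty interior. For $\theta\in\SS^{n-1}$ and $y\in\theta^\perp$, let $X_\theta K(y)$ be the length of the chord $K\cap(y+\RR\theta)$. The \emph{chord integral} of order $q>0$ is
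\begin{equation}\label{eq:defn-I}
I_q(K):=\frac1{|\SS^{n-1}|}\int_{\SS^{n-1}}I_{q,\theta}(K)\,d\theta,
\qquad I_{q,\theta}(K):=\int_{\theta^\perp}(X_\theta K)^q\,dy .
\end{equation}
It is homogeneous of degree $N:=n+q-1$, and $I_1$ is the volume. Up to constant factors (see Lemma \ref{lemm:santalo}), the other members of the family are the fractional perimeters
\[
P_s(K):=\iint_{K\times(\RR^n\setminus K)}\frac{dx\,dy}{|x-y|^{n+s}},\qquad 0<s<1,\quad q=1-s,
\]
and the Riesz energies
\[
R_a(K):=\iint_{K\times K}|x-y|^a\,dx\,dy,\qquad a>-n,\quad q=n+1+a .
\]
In particular, $q=3$ gives the Coulomb energy when $n\geq3$.

Chord integrals go back to Crofton and Blaschke (see \cite{Santalo}). Lutwak--Xi--Yang--Zhang \cite{LXYZ} showed that the first variation of $I_q$ under Minkowski addition is a measure $F_q(K,\cdot)$ on $\SS^{n-1}$, the \emph{chord measure}. For $q=1$ it is the surface area measure. They solved the existence part of the resulting Minkowski problem for all $q>0$: a finite measure is a chord measure if and only if it is centered and is not supported in a closed hemisphere. Uniqueness was left open.

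In the classical case, uniqueness comes from the Brunn--Minkowski inequality. The missing part of the theory is therefore the following.

\begin{prob}\label{prob:main}
For which $q>0$ do these statements hold for all convex bodies $K,L\subset\RR^n$?
\begin{enumerate}[label=(\alph*)]
\item $I_q(K+L)^{1/N}\geq I_q(K)^{1/N}+I_q(L)^{1/N}$.
\item If $F_q(K,\cdot)=F_q(L,\cdot)$, then $L$ is a translate of $K$.
\end{enumerate}
\end{prob}

We answer both questions in every dimension, for all $q$ outside the interval $(n+3,n+4)$.

\begin{theo}\label{theo:main}
If $0<q\leq n+3$, then \textup{(a)} and \textup{(b)} hold. Equality holds in \textup{(a)} if and only if $K$ and $L$ are homothetic.
\end{theo}

\begin{theo}\label{theo:fail}
If $q\geq n+4$, then \textup{(a)} and \textup{(b)} both fail for a pair of rectangular boxes.
\end{theo}

Thus, for an integer $q\geq1$, each of (a) and (b) holds exactly when $q\leq n+3$. For $q<1$, Theorem \ref{theo:main} reads
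\[
P_s(K+L)^{\frac1{n-s}}\geq P_s(K)^{\frac1{n-s}}+P_s(L)^{\frac1{n-s}}.
\]

To our knowledge, (a) was previously known only at isolated exponents. For $q=1$ and $q=n+1$ it is the Brunn--Minkowski inequality for volume, and the limit $q\to0$ is the one for surface area \cite[Chapter 7]{Schneider}. For $q=n+3$ it follows from Hadwiger's inequality for the polar moment of inertia \cite{Hadwiger}.

\subsection{Comparing directions through the volume}
Chord integrals also appear in work of Chodosh--Ruohoniemi \cite{CR}. In their study of the liquid drop model, they use Santal\'o's formula to pass from Coulomb energies to moments of the chord length. They then compare these moments with the first moment, which is the volume.

We also use the first moment, but in each direction separately, and exploit the fact that the first moment is the same in all directions. For $0<q<1$ and planar convex bodies of \emph{equal area}, this gives (Proposition \ref{prop:planar})
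\begin{equation}\label{eq:planar}
I_{q,\theta}((1-t)K+tL)\geq(1-t)I_{q,\theta}(K)+tI_{q,\theta}(L).
\end{equation}
This inequality is linear, so it can be summed over directions. In higher dimensions it is enough to control sums over two directions (Lemma \ref{lemm:two}), and two directions lie in a plane.

The range $n+1<q\leq n+3$ is handled in the same spirit, with parallel hyperplane sections replacing parallel chords. The range $1<q\leq n+1$ is a short deduction from a theorem of Cordero-Erausquin--Rotem \cite{CER} on symmetric bodies (see also Sadovsky--Zhang \cite{SZ}), and there the main work is theirs.

\subsection{Other results related to Problem \ref{prob:main}}
\begin{enumerate}
\item Xi--Yang--Zhang--Zhao \cite{XYZZ} and Guo--Xi--Zhao \cite{GXZ} proved existence theorems for the $L_p$ version of the chord Minkowski problem. Li \cite{Li} found non-uniqueness for certain $p<0$. Problem \ref{prob:main} concerns $p=1$.
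\item Brunn--Minkowski inequalities are known for the Newtonian capacity, by Borell \cite{Borell}, and for the $1$-Riesz capacity, by Novaga--Ruffini \cite{NR}. Those functionals are governed by a boundary value problem, on which the proofs rely.
\end{enumerate}
See also \cite{DM} for a recent appearance of chord integrals in the study of tangent-point energies.

\subsection{Remarks}
\begin{enumerate}
\item We do not determine which $q\in(n+3,n+4)$ satisfy (a) or (b).
\item For $0<q<1$, the proof of inequality (a) allows any non-zero finite measure in place of $d\theta$ in \eqref{eq:defn-I}. It therefore covers Ludwig's anisotropic fractional perimeters \cite{Ludwig}.
\item Theorem \ref{theo:main} gives sharp lower bounds for the total fractional mean curvature of a convex body and for the boundary-interior interaction considered in \cite{CR}. See Corollary \ref{coro:balls}.
\end{enumerate}

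\subsection{Organization}
Section \ref{sec:PL} fixes notation and states the Pr\'ekopa--Leindler inequality. Section \ref{sec:santalo} expresses the energies through chords and gives the reduction to two directions. The three ranges of $q$ are treated in Sections \ref{sec:frac}, \ref{sec:singular} and \ref{sec:increasing}. Theorem \ref{theo:main} is proved in Section \ref{sec:proof} and Theorem \ref{theo:fail} in Section \ref{sec:fail}. Appendix \ref{sec:balls} records some consequences.

\section{The Pr\'ekopa--Leindler inequality}\label{sec:PL}
For convex bodies $K,L$ we write
\[
K_t:=(1-t)K+tL,\qquad M:=K_{1/2}.
\]
Call $q$ \emph{admissible} if the following two statements hold for all $K,L$:
\begin{enumerate}[label=(\roman*)]
\item $I_q(M)^2\geq I_q(K)I_q(L)$;
\item if $I_q(K)=I_q(M)=I_q(L)$, then $L$ is a translate of $K$.
\end{enumerate}
The Brunn--Minkowski theorem \cite[Theorem 7.1.1]{Schneider} says that $q=1$ is admissible.

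We will use the Pr\'ekopa--Leindler inequality together with its equality case, which is due to Dubuc \cite{Dubuc}.

\begin{theo}\label{theo:PL}
Let $f,g,h:\RR^d\to[0,\infty)$ be integrable, with $h(\frac{x+y}2)^2\geq f(x)g(y)$ for all $x,y$. Then $(\int h)^2\geq\int f\int g$. If $\int f=\int g=\int h>0$, then $f,g,h$ are translates of one another up to null sets.
\end{theo}

We also use its standard consequence that marginals and convolutions of log-concave functions are log-concave \cite{Prekopa}.

\section{Santal\'o's formula and pairs of directions}\label{sec:santalo}
For $x\in K$ set $\ell(x,\theta):=\max\{r\geq0:x+r\theta\in K\}$. The following identities are well known. For the Coulomb kernel, the computation is the one in \cite[\S4]{CR}.

\begin{lemm}\label{lemm:santalo}
For $0<s<1$ and $a>-n$,
\[
P_s(K)=\frac{|\SS^{n-1}|}{s(1-s)}I_{1-s}(K),\qquad
R_a(K)=\frac{|\SS^{n-1}|\,I_{n+1+a}(K)}{(n+a)(n+1+a)}.
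\]
\end{lemm}
\begin{proof}
Integrating along each chord parallel to $\theta$, and then over $\theta$, gives Santal\'o's formula in the form
\[
\int_{\SS^{n-1}}\int_K\ell(x,\theta)^{q-1}\,dx\,d\theta=\frac{|\SS^{n-1}|}{q}I_q(K).
\]
Since $K$ is convex, polar coordinates at an interior point $x$ give
\[
\int_{\RR^n\setminus K}\frac{dy}{|x-y|^{n+s}}=\int_{\SS^{n-1}}\frac{\ell^{-s}}s\,d\theta,\qquad
\int_K|x-y|^a\,dy=\int_{\SS^{n-1}}\frac{\ell^{n+a}}{n+a}\,d\theta.
\]
Now integrate in $x$.
\end{proof}

The functional $I_{q,\theta}$ is monotone, homogeneous and translation invariant. It is therefore continuous on convex bodies, and the same is true of $I_q$. Rotating the body shows that $I_{q,\theta}(K)$ is also continuous in $\theta$.

Sums of log-concave functions need not be log-concave. The next lemma says that it suffices to test sums of two terms. It is an elementary relative of the criteria for common interlacing of polynomials (cf.\ \cite{CS}).

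\begin{lemm}\label{lemm:two}
Let $A,B,C:\SS^{n-1}\to(0,\infty)$ be continuous. Suppose that
\begin{equation}\label{eq:two}
(wB_\theta+w'B_{\theta'})^2\geq(wA_\theta+w'A_{\theta'})(wC_\theta+w'C_{\theta'})
\end{equation}
for all $\theta,\theta'\in\SS^{n-1}$ and $w,w'\geq0$. Then $(\int B)^2\geq\int A\int C$ with respect to every finite measure on $\SS^{n-1}$. If $\int A\,d\theta=\int B\,d\theta=\int C\,d\theta$, then $A_\theta=B_\theta=C_\theta$ for some $\theta$.
\end{lemm}
\begin{proof}
By \eqref{eq:two} with $w'=0$, the roots of $p_\theta(\lambda):=A_\theta\lambda^2-2B_\theta\lambda+C_\theta$ are real. They are positive because $A,B,C>0$. Let $\Lambda_\theta$ be the closed interval between them.

Suppose that $\Lambda_\theta$ and $\Lambda_{\theta'}$ are disjoint, and choose $\lambda_0$ strictly between them. At $\lambda_0$, both polynomials are positive and their derivatives have opposite signs. Some combination $wp_\theta+w'p_{\theta'}$ with $w,w'>0$ thus has a positive minimum at $\lambda_0$. Its discriminant is negative, contradicting \eqref{eq:two}.

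The intervals therefore meet pairwise, so they all contain the supremum $\lambda$ of their left endpoints. This means that
\begin{equation}\label{eq:lambda}
\lambda A_\theta+\lambda^{-1}C_\theta\leq2B_\theta\quad\text{for all }\theta.
\end{equation}
Integrating and applying AM-GM proves the first claim.

If the three integrals with respect to $d\theta$ agree, then $\lambda=1$, and \eqref{eq:lambda} is an equality everywhere by continuity. The function $A-C$ has mean zero on a connected space, so it vanishes at some $\theta$. At that point $A_\theta=B_\theta=C_\theta$.
\end{proof}

\section{The fractional perimeter}\label{sec:frac}
In this section $0<q<1$.

\subsection{Planar bodies of equal area}
We match the chords of two bodies by a monotone map, as in the classical proofs of Kneser--S\"uss and Henstock--Macbeath (see \cite[\S7.1]{Schneider}). The equality of areas then supplies a gain over the usual estimate.

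\begin{prop}\label{prop:planar}
If $K,L\subset\RR^2$ are convex bodies with $|K|=|L|$, then \eqref{eq:planar} holds for all $\theta\in\SS^1$ and $0<t<1$.
\end{prop}
\begin{proof}
By symmetry we may assume that $I_{q,\theta}(L)=\rho^{1+q}I_{q,\theta}(K)$ with $\rho\geq1$. The functions $u:=X_\theta K$ and $v:=X_\theta L$ are positive and concave on the interiors $Y_K$ and $Y_L$ of the projections of $K$ and $L$ to $\theta^\perp$. Let $T:Y_K\to Y_L$ be the increasing $C^1$ bijection with
\[
v(T)^q\,T'=\rho^{1+q}u^q .
\]
Set $Z:=v(T)/u$, so that $T'=\rho^{1+q}Z^{-q}$. We use two probability measures on $Y_K$:
\[
d\mu:=\frac{u^q\,dy}{I_{q,\theta}(K)},\qquad d\nu:=\frac{u\,dy}{|K|}.
\]

The chord of $K_t$ over $(1-t)y+tT(y)$ has length at least $(1-t)u(y)+tv(T(y))$. Changing variables, we get
\begin{equation}\label{eq:transport}
\frac{I_{q,\theta}(K_t)}{I_{q,\theta}(K)}\geq\int G(Z)\,d\mu,\qquad
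G(z):=(1-t+tz)^q(1-t+t\rho^{1+q}z^{-q}).
\end{equation}
Since $G(1)=1-t+t\rho^{1+q}$, it suffices to show that $\int G(Z)\,d\mu\geq G(1)$.

Both factors of $G(e^\tau)$ are log-convex in $\tau$, so $G(e^\tau)$ is convex. Its logarithmic derivative is
\[
q\left(\frac{tz}{1-t+tz}-\frac{t\rho^{1+q}z^{-q}}{1-t+t\rho^{1+q}z^{-q}}\right),\qquad z=e^\tau,
\]
which vanishes at $z=\rho$. Hence $G\geq G(\rho)$. Because $\rho^{-1}\leq\rho$, the tangent line to $G(e^\tau)$ at $\tau=-\log\rho$ has slope $-\kappa\leq0$. This gives
\begin{equation}\label{eq:tangent}
G(z)\geq G(\rho^{-1})-\kappa\log(\rho z)\geq G(\rho^{-1})-\kappa\,\frac{(\rho z)^{1-q}-1}{1-q}.
\end{equation}

We now bring in the first moment of the chord length:
\[
|K|=|L|=\int v(T)\,T'\,dy=\rho^{1+q}|K|\int Z^{1-q}\,d\nu .
\]
Thus $\int(\rho Z)^{1-q}\,d\nu=\rho^{-2q}\leq1$, and \eqref{eq:tangent} yields $\int G(Z)\,d\nu\geq G(\rho^{-1})$.

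It remains to pass from $\nu$ to $\mu$. Concavity of $u$ gives $|K|\geq\frac12|Y_K|\sup u$, so
\[
\frac{d\nu}{d\mu}=\frac{u^{1-q}\int u^q\,dy}{|K|}\leq\frac{|Y_K|\sup u}{|K|}\leq2 .
\]
Hence $\mu-\frac12\nu$ is a non-negative measure of mass $\frac12$, and
\begin{align*}
\int G(Z)\,d\mu&=\frac12\int G(Z)\,d\nu+\int G(Z)\,d\big(\mu-\tfrac12\nu\big)\\
&\geq\tfrac12G(\rho^{-1})+\tfrac12G(\rho)\geq G(1).
\end{align*}
The last inequality is the convexity of $G(e^\tau)$.
\end{proof}

\begin{coro}\label{coro:planar}
Let $J=wI_{q,\theta}+w'I_{q,\theta'}$, where $\theta,\theta'\in\SS^1$ and $w,w'\geq0$. Then $J(M)^2\geq J(K)J(L)$ for all convex bodies $K,L\subset\RR^2$.
\end{coro}
\begin{proof}
Write $K=\alpha K'$ and $L=\beta L'$ with $|K'|=|L'|=1$. Put $t=\frac\beta{\alpha+\beta}$ and $\gamma=\frac1{1+q}$. Then $M=\frac{\alpha+\beta}2((1-t)K'+tL')$, and $J^\gamma$ is homogeneous of degree one. Proposition \ref{prop:planar} and the concavity of $x\mapsto x^\gamma$ give
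\[
J(M)^\gamma\geq\frac{\alpha+\beta}2\big((1-t)J(K')+tJ(L')\big)^\gamma\geq\frac{J(K)^\gamma+J(L)^\gamma}2 .
\]
The claim follows by AM-GM.
\end{proof}

\subsection{Slicing by planes}
\begin{prop}\label{prop:frac}
Every $q\in(0,1)$ is admissible.
\end{prop}
\begin{proof}
We check \eqref{eq:two} for
\[
A_\theta=I_{q,\theta}(K),\qquad B_\theta=I_{q,\theta}(M),\qquad C_\theta=I_{q,\theta}(L).
\]
For $n=2$ this is Corollary \ref{coro:planar}. For $n\geq3$, choose a two-dimensional subspace $E$ containing $\theta$ and $\theta'$, and let $J$ be the functional of Corollary \ref{coro:planar} on convex bodies in $E$. For $z\in E^\perp$ put $K^z:=\{x\in E:x+z\in K\}$. Define $f_K(z):=J(K^z)$ if $z$ is interior to the projection of $K$ to $E^\perp$, and $f_K(z):=0$ otherwise. By Fubini's theorem,
\[
\int_{E^\perp}f_K\,dz=wI_{q,\theta}(K)+w'I_{q,\theta'}(K).
\]
We have $M^{(z+z')/2}\supset\frac12(K^z+L^{z'})$, and $J$ is monotone. Corollary \ref{coro:planar} therefore gives $f_M(\frac{z+z'}2)^2\geq f_K(z)f_L(z')$. Now Theorem \ref{theo:PL} gives \eqref{eq:two}, and Lemma \ref{lemm:two} gives (i).

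Suppose that $I_q(K)=I_q(M)=I_q(L)$. By Lemma \ref{lemm:two}, there is a direction $\theta$ for which $(X_\theta K)^q$, $(X_\theta L)^q$ and $(X_\theta M)^q$ have the same integral. These functions satisfy the hypothesis of Theorem \ref{theo:PL}, so they are translates of one another. In particular $|K|=|L|=|M|$. Since $q=1$ is admissible, (ii) follows.
\end{proof}

\section{Riesz energies with a singular kernel}\label{sec:singular}
Here we sort pairs of points by their midpoint, which produces origin-symmetric sets. For those, Cordero-Erausquin--Rotem \cite{CER} proved the following.

\begin{theo}\label{theo:CER}
Let $W:[0,\infty)\to\RR$ be non-decreasing, with $\tau\mapsto W(e^\tau)$ convex, and let $d\mu=e^{-W(|z|)}dz$. Then
\[
\mu(K_t)^{1/n}\geq(1-t)\mu(K)^{1/n}+t\mu(L)^{1/n}
\]
for all origin-symmetric convex bodies $K,L\subset\RR^n$ and $0\leq t\leq1$.
\end{theo}

\begin{prop}\label{prop:singular}
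Every $q\in(1,n+1]$ is admissible.
\end{prop}
\begin{proof}
Let $a=q-n-1\in(-n,0]$ and $d\mu=|z|^a\,dz$. Apply Theorem \ref{theo:CER} with $W(r)=-\frac a2\log(\varepsilon^2+r^2)$ and let $\varepsilon\to0$. By monotone convergence, its conclusion holds for $\mu$.

The set $K[p]:=(K-p)\cap(p-K)$ is an origin-symmetric convex body when $p$ is interior to $K$, and it is a null set otherwise. Put $f_K(p):=\mu(K[p])$. The substitution $x=p+z$, $y=p-z$ gives
\[
R_a(K)=2^{n+a}\int_{\RR^n}f_K(p)\,dp .
\]
Since $M[\frac{p+p'}2]\supset\frac12(K[p]+L[p'])$, we have $f_M(\frac{p+p'}2)^2\geq f_K(p)f_L(p')$. Theorem \ref{theo:PL} and Lemma \ref{lemm:santalo} now give (i). Under the hypothesis of (ii), the functions $f_K$ and $f_L$ are translates of each other, and hence so are their supports $K$ and $L$.
\end{proof}

\section{Riesz energies with an increasing kernel}\label{sec:increasing}
In this section $0<a\leq2$. For signed measures on $\RR$ with finite second moments, set
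\[
Q(\sigma,\sigma'):=\iint|r-r'|^a\,d\sigma(r)\,d\sigma'(r').
\]
By Schoenberg's theorem \cite{Schoenberg}, $Q(\sigma,\sigma)\leq0$ whenever $\sigma(\RR)=0$.

The next lemma takes the place of Proposition \ref{prop:planar}. Its proof adapts a known derivation of the one-dimensional Brascamp--Lieb inequality from Hoeffding's covariance identity (cf.\ \cite{MO,SW}).

\begin{lemm}\label{lemm:ode}
Let $g_0:\RR^2\to[0,\infty)$ be log-concave, bounded and compactly supported, with positive integral. Let $g$ be its convolution with a Gaussian density. Put
\[
m(t):=\int g(t,r)\,dr,\qquad F(t):=\iint|r-r'|^a g(t,r)g(t,r')\,dr\,dr',
\]
and $c:=2m'/m$. Then
\begin{equation}\label{eq:ode}
F''-2cF'+c^2F\leq0 .
\end{equation}
\end{lemm}
\begin{proof}
Write $g=e^{-U}$, with $U$ smooth and convex. The function $g$ is a Gaussian times the Laplace transform of a compactly supported measure. Hence $D^2U$ is bounded and $g$ has Gaussian decay. This justifies the differentiations, the integration by parts and the uses of Fubini's theorem below.

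Fix $t_0$, and multiply $g$ by $m(t_0)^{-1}e^{-c(t_0)(t-t_0)/2}$. This leaves $D^2U$ unchanged. It reduces \eqref{eq:ode} at $t_0$ to the claim that $F''(t_0)\leq0$ when $m(t_0)=1$ and $m'(t_0)=0$. From now on everything is evaluated at $t=t_0$.

Let $d\mu=g\,dr$. For functions $\phi(r)$ and $\Psi(r,r')$, write
\[
\phi^\sharp(r,r'):=\phi(r)+\phi(r'),\qquad
\bangle{\Psi}:=\iint\Psi(r,r')\,|r-r'|^a\,d\mu(r)\,d\mu(r').
\]
Then
\begin{equation}\label{eq:second}
F''=\bangle{(U_t^\sharp)^2}-\bangle{U_{tt}^\sharp}.
\end{equation}
For $\xi\in\RR$ let $\chi_\xi:=\mathbf 1_{(\xi,\infty)}-\mu((\xi,\infty))$. Note that $\int|\chi_\xi(r)|\,d\xi$ grows at most linearly in $r$. Both $U_t$ and $U_r$ have mean zero with respect to $\mu$, so
\begin{equation}\label{eq:hoeffding}
U_t=\int U_{tr}(\xi)\chi_\xi\,d\xi,\qquad U_r=\int U_{rr}(\xi)\chi_\xi\,d\xi .
\end{equation}
We need two properties of the symmetric kernel $\Gamma(\xi,\eta):=\bangle{\chi_\xi^\sharp\chi_\eta^\sharp}$.

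First, $\Gamma\geq0$. For $\xi\leq\eta$, write the restrictions of $\mu$ to the disjoint sets $(-\infty,\xi]$ and $(\eta,\infty)$ as $p_-\mu_-$ and $p_+\mu_+$, where $\mu_\pm$ are probability measures. Let $\sigma:=\mu_-+\mu_+-2\mu$. Using $\chi_\xi=p_--\mathbf 1_{(-\infty,\xi]}$ and $\chi_\eta=\mathbf 1_{(\eta,\infty)}-p_+$, we expand
\begin{align*}
\Gamma(\xi,\eta)&=2p_-p_+\big(2Q(\mu_-,\mu)+2Q(\mu_+,\mu)-2Q(\mu,\mu)-Q(\mu_-,\mu_+)\big)\\
&=p_-p_+\big(Q(\mu_-,\mu_-)+Q(\mu_+,\mu_+)-Q(\sigma,\sigma)\big).
\end{align*}
This is non-negative because $\sigma(\RR)=0$.

Second, $|r-r'|^a$ is annihilated by $\partial_r+\partial_{r'}$. By \eqref{eq:hoeffding} and an integration by parts,
\begin{equation}\label{eq:row}
\begin{split}
\int\Gamma(\xi,\eta)U_{rr}(\eta)\,d\eta
&=-\iint\chi_\xi^\sharp\,|r-r'|^a\,(\partial_r+\partial_{r'})\big(g(r)g(r')\big)\,dr\,dr'\\
&=2g(\xi)\int|\xi-r|^a\,d\mu(r).
\end{split}
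\end{equation}

Convexity of $U$ gives $U_{tr}^2\leq U_{tt}U_{rr}$, and so
\[
U_{tr}(\xi)U_{tr}(\eta)\leq\tfrac12\big(U_{tt}(\xi)U_{rr}(\eta)+U_{tt}(\eta)U_{rr}(\xi)\big).
\]
Multiply by $\Gamma\geq0$ and integrate. With \eqref{eq:hoeffding} and \eqref{eq:row}, this yields
\begin{align*}
\bangle{(U_t^\sharp)^2}&=\iint\Gamma(\xi,\eta)U_{tr}(\xi)U_{tr}(\eta)\,d\xi\,d\eta\\
&\leq\iint\Gamma(\xi,\eta)U_{tt}(\xi)U_{rr}(\eta)\,d\xi\,d\eta=\bangle{U_{tt}^\sharp}.
\end{align*}
Hence $F''\leq0$ by \eqref{eq:second}.
\end{proof}

\begin{prop}\label{prop:increasing}
Every $q\in(n+1,n+3]$ is admissible.
\end{prop}
\begin{proof}
Let $a=q-n-1$ and
\[
R_{a,\theta}(K):=\iint_{K\times K}|(x-y)\cdot\theta|^a\,dx\,dy .
\]
This is continuous in $K$ and $\theta$. By Lemma \ref{lemm:santalo}, its integral over $\theta$ is a fixed positive multiple of $I_q(K)$.

For $0\leq t\leq1$, let $g_\theta(t,r)$ be the $(n-1)$-dimensional volume of $K_t\cap\{x\cdot\theta=r\}$, and set $g_\theta=0$ for other $t$. This function is log-concave, being a marginal of the indicator of the convex set $\{(t,x):0\leq t\leq1,\ x\in K_t\}$. Apply Lemma \ref{lemm:ode} to it, using the centered Gaussian of covariance $\varepsilon^2\,\mathrm{Id}$, and call the resulting function $F_\theta$.

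The integral $\int g_\theta(t,r)\,dr=|K_t|$ does not depend on $\theta$. Hence the coefficient $c$ in \eqref{eq:ode} is the same for all directions. Every non-zero combination $J=wF_\theta+w'F_{\theta'}$ with $w,w'\geq0$ thus satisfies \eqref{eq:ode}, and
\[
(\log J)''\leq-(J'/J-c)^2\leq0 .
\]

Fix $0<t<1$ and let $\varepsilon\to0$. The smoothed functions converge to $g_\theta(t,r)$ for all but at most two values of $r$, and they have a common Gaussian bound. So $F_\theta(t)\to R_{a,\theta}(K_t)$. It follows that $wR_{a,\theta}(K_t)+w'R_{a,\theta'}(K_t)$ is log-concave on $(0,1)$, and by continuity on $[0,1]$. This proves \eqref{eq:two} for the values of $R_{a,\theta}$ at $K,M,L$. Lemma \ref{lemm:two} gives (i).

Under the hypothesis of (ii), Lemma \ref{lemm:two} provides a direction $\theta$ with $R_{a,\theta}(K)=R_{a,\theta}(M)=R_{a,\theta}(L)$. Apply Theorem \ref{theo:PL} to the restrictions of the log-concave function $((x-y)\cdot\theta)_+^a$ to $K\times K$, $L\times L$ and $M\times M$. Their supports are translates of one another. The first support is $\{(x,y)\in K\times K:(x-y)\cdot\theta\geq0\}$, and its projection to the $x$ factor is $K$. Likewise the second projects to $L$. Hence $L$ is a translate of $K$.
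\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}
Let $\nu_K$ be the outer unit normal of $K$, defined almost everywhere on $\partial K$, and let $h_L$ be the support function of $L$. The chord measure is defined by
\begin{equation}\label{eq:chord-measure}
F_q(K,\omega):=\frac{2q}{|\SS^{n-1}|}\int_{\nu_K^{-1}(\omega)}\int_{\{\theta\cdot\nu_K(x)<0\}}\ell(x,\theta)^{q-1}\,d\theta\,dx
\end{equation}
for Borel sets $\omega\subset\SS^{n-1}$. We quote the first variation formula from \cite{LXYZ}.

\begin{theo}\label{theo:variation}
For $q>0$ and convex bodies $K,L$, the measure $F_q(K,\cdot)$ is finite and
\[
\frac{d}{dt}\Big|_{t=0^+}I_q(K+tL)=\int_{\SS^{n-1}}h_L\,dF_q(K,\cdot).
\]
\end{theo}

Taking $L=K$ gives $\int h_K\,dF_q(K,\cdot)=NI_q(K)$.

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Propositions \ref{prop:frac}, \ref{prop:singular} and \ref{prop:increasing} and the classical case $q=1$, every $q\in(0,n+3]$ is admissible. By (i), the continuous function $t\mapsto\log I_q(K_t)$ is midpoint concave, hence concave, for any pair of bodies.

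Write $K=\alpha K'$ and $L=\beta L'$ with $I_q(K')=I_q(L')=1$. The concave function $t\mapsto\log I_q((1-t)K'+tL')$ vanishes at $0$ and $1$. It is therefore non-negative at $t=\frac\beta{\alpha+\beta}$, which says that $I_q(K+L)\geq(\alpha+\beta)^N$. This is (a). If equality holds, the function vanishes identically, and $L'$ is a translate of $K'$ by (ii). Conversely, homothetic bodies give equality by homogeneity.

By (a), the function $\varphi(t):=I_q(K+tL)^{1/N}$ is concave for $t\geq0$ and satisfies $\varphi(t)\geq\varphi(0)+tI_q(L)^{1/N}$. Theorem \ref{theo:variation} then gives
\begin{equation}\label{eq:Mink}
\frac1N\int_{\SS^{n-1}}h_L\,dF_q(K,\cdot)\geq I_q(K)^{1-\frac1N}I_q(L)^{\frac1N}.
\end{equation}
If equality holds here, then $\varphi(1)\leq\varphi(0)+\varphi'(0)$ forces equality in (a). So equality holds in \eqref{eq:Mink} exactly for homothetic bodies.

Finally, suppose that $F_q(K,\cdot)=F_q(L,\cdot)$. The left side of \eqref{eq:Mink} is then $I_q(L)$. Since $N>1$, we get $I_q(L)\geq I_q(K)$, and by symmetry $I_q(L)=I_q(K)$. Thus \eqref{eq:Mink} is an equality. The bodies are homothetic and have the same chord integral, so they are translates. This is (b).
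\end{proof}

\section{Proof of Theorem \ref{theo:fail}}\label{sec:fail}
Let $a=q-n-1\geq3$. We begin with rectangles.

\begin{lemm}\label{lemm:square}
Let $\psi(t)$ be the planar Riesz energy $R_a$ of a rectangle with sides $1+t$ and $1-t$. Then $\psi(t)>\psi(0)$ for small $t\neq0$.
\end{lemm}
\begin{proof}
If $\vartheta$ is the polar angle of $z$, then $\psi(t)$ equals
\[
(1-t^2)^2\int_{[-1,1]^2}|z|^a(1+t^2+2t\cos2\vartheta)^{a/2}(1-|z_1|)(1-|z_2|)\,dz .
\]
The function $\psi$ is even, so it suffices to prove that $\psi''(0)>0$. Differentiate twice, restrict to $0\leq\vartheta\leq\frac\pi4$ by symmetry, and integrate in $|z|$. This shows that $\psi''(0)$ is a positive multiple of
\begin{equation}\label{eq:square}
\int_0^{\pi/4}\big(a-4+a(a-2)\cos^22\vartheta\big)\,k\,d\vartheta,
\end{equation}
where
\[
k:=(1+\tau^2)^{1+\frac a2}\Big(1-\frac{a+2}{a+4}\tau\Big),\qquad\tau:=\tan\vartheta\in[0,1].
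\]
For $a\geq4$, the integral \eqref{eq:square} is clearly positive. For $3\leq a<4$,
\[
k\geq\big(1+\tfrac52\tau^2\big)\big(1-\tfrac34\tau\big)=\tfrac78+\tfrac18(1-\tau)(1-5\tau+15\tau^2)\geq\tfrac78,
\]
and so
\[
a(a-2)\int_0^{\pi/4}k\cos^22\vartheta\,d\vartheta\geq\frac{21\pi}{64}>1 .
\]
In the same range, $(1+\tau^2)^{a/2}\leq2^{(a-3)/2}(1+2\tau^2)$ and $(4-a)2^{(a-3)/2}\leq1$. Therefore
\[
(4-a)\int_0^{\pi/4}k\,d\vartheta\leq\int_0^1(1+2\tau^2)\big(1-\tfrac57\tau\big)\,d\tau=\frac{20}{21}<1 .
\]
Hence \eqref{eq:square} is positive in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:fail}]
Let $K(b)$ be the origin-centered coordinate box with sides $b_1,b_2,\varepsilon b_3,\dots,\varepsilon b_n$, and put $\Phi_\varepsilon(b):=\varepsilon^{-2(n-2)}R_a(K(b))$. Explicitly, with $z=x-y$,
\[
\Phi_\varepsilon(b)=(b_1\cdots b_n)^2\iint_{[0,1]^n\times[0,1]^n}\Big(b_1^2z_1^2+b_2^2z_2^2+\varepsilon^2\sum_{i\geq3}b_i^2z_i^2\Big)^{a/2}dx\,dy .
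\]
We maximize $\Phi_\varepsilon$ on the simplex $\{b_i\geq0,\ \sum b_i=1\}$. All maximizers are interior. By Lemma \ref{lemm:square}, no maximizer of $\Phi_0$ has $b_1=b_2$. Since $\Phi_\varepsilon\to\Phi_0$ uniformly, we can fix $\varepsilon>0$ for which the same is true of $\Phi_\varepsilon$.

Let $b$ be a maximizer, let $K=K(b)$, and let $L$ be the image of $K$ under the exchange of the first two coordinates. Then $L$ is not a translate of $K$. The box $M$ corresponds to a point of the simplex whose first two coordinates agree. Hence $I_q(M)<I_q(K)=I_q(L)$, and (a) fails.

The measure $F_q(K,\cdot)$ is even and supported on $\{\pm e_1,\dots,\pm e_n\}$. By Theorem \ref{theo:variation} applied to boxes, its mass at $e_i$ is the derivative of $I_q$ with respect to the $i$-th side length. The Lagrange condition at $b$ gives $\partial_1\Phi_\varepsilon=\partial_2\Phi_\varepsilon$, so the masses at $e_1$ and $e_2$ agree. Thus $F_q(K,\cdot)$ is invariant under the exchange of the first two coordinates. This means that $F_q(L,\cdot)=F_q(K,\cdot)$, and (b) fails.
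\end{proof}

\appendix
\section{Extremal properties of the ball}\label{sec:balls}
Let $B$ be the unit ball. The fractional mean curvature of $K$ at $x\in\partial K$ is
\[
H_s(x):=\mathrm{p.v.}\int_{\RR^n}\frac{\mathbf 1_{\RR^n\setminus K}(y)-\mathbf 1_K(y)}{|x-y|^{n+s}}\,dy .
\]

\begin{coro}\label{coro:balls}
Let $K\subset\RR^n$ be a convex body with mean width $\bar w(K)$. For $0<s<1$, $-n<a\leq2$ and $0<q\leq n+3$,
\begin{align*}
\int_{\partial K}H_s&\geq(n-s)\,P_s(B)^{\frac1{n-s}}P_s(K)^{1-\frac1{n-s}},\\
\iint_{K\times\partial K}|x-y|^a\,dx\,dy&\geq\frac{2n+a}2\,R_a(B)^{\frac1{2n+a}}R_a(K)^{1-\frac1{2n+a}},\\
I_q(K)&\leq\big(\tfrac12\bar w(K)\big)^{n+q-1}I_q(B).
\end{align*}
Each inequality is strict unless $K$ is a ball, in which case it is an equality.
\end{coro}
\begin{proof}
Use polar coordinates at a boundary point $x$ with a unique normal, pairing opposite rays in the case of $H_s$. With integration over $\{\theta\cdot\nu_K(x)<0\}$, this gives
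\[
H_s(x)=\frac2s\int\ell(x,\theta)^{-s}\,d\theta,\qquad
\int_K|x-y|^a\,dy=\int\frac{\ell(x,\theta)^{n+a}}{n+a}\,d\theta .
\]
By \eqref{eq:chord-measure} and Lemma \ref{lemm:santalo}, the first two inequalities are therefore \eqref{eq:Mink} with $L=B$. The third is \eqref{eq:Mink} for the pair $(B,K)$, because $F_q(B,\cdot)$ is rotation invariant and has mass $NI_q(B)$. The equality cases are those of \eqref{eq:Mink}.
\end{proof}

A lower bound for $\int_{\partial K}H_s$ in terms of the classical perimeter, without a sharp constant, is due to Cabr\'e--Cozzi--Csat\'o \cite{CCC}.

\begin{thebibliography}{XYZZ23}

\bibitem[Bor83]{Borell} C. Borell, \emph{Capacitary inequalities of the Brunn--Minkowski type}, Math. Ann. \textbf{263} (1983).

\bibitem[CCC23]{CCC} X. Cabr\'e, M. Cozzi and G. Csat\'o, \emph{A fractional Michael--Simon Sobolev inequality on convex hypersurfaces}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{40} (2023).

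\bibitem[CR25]{CR} O. Chodosh and I. Ruohoniemi, \emph{On minimizers in the liquid drop model}, Comm. Pure Appl. Math. \textbf{78} (2025).

\bibitem[CS07]{CS} M. Chudnovsky and P. Seymour, \emph{The roots of the independence polynomial of a clawfree graph}, J. Combin. Theory Ser. B \textbf{97} (2007).

\bibitem[CER23]{CER} D. Cordero-Erausquin and L. Rotem, \emph{Improved log-concavity for rotationally invariant measures of symmetric convex sets}, Ann. Probab. \textbf{51} (2023).

\bibitem[DM26]{DM} A. Dohmen and H. von der Mosel, \emph{Round hyperspheres uniquely minimize most tangent-point energies}, arXiv:2611.22920.

\bibitem[Dub77]{Dubuc} S. Dubuc, \emph{Crit\`eres de convexit\'e et in\'egalit\'es int\'egrales}, Ann. Inst. Fourier \textbf{27} (1977).

\bibitem[GXZ24]{GXZ} L. Guo, D. Xi and Y. Zhao, \emph{The $L_p$ chord Minkowski problem in a critical interval}, Math. Ann. \textbf{389} (2024).

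\bibitem[Had56]{Hadwiger} H. Hadwiger, \emph{Konkave Eik\"orperfunktionale und h\"ohere Tr\"agheitsmomente}, Comment. Math. Helv. \textbf{30} (1956).

\bibitem[Li24]{Li} Y. Li, \emph{Nonuniqueness of solutions to the $L_p$ chord Minkowski problem}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem[Lud14]{Ludwig} M. Ludwig, \emph{Anisotropic fractional perimeters}, J. Differential Geom. \textbf{96} (2014).

\bibitem[LXYZ24]{LXYZ} E. Lutwak, D. Xi, D. Yang and G. Zhang, \emph{Chord measures in integral geometry and their Minkowski problems}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem[MO13]{MO} G. Menz and F. Otto, \emph{Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential}, Ann. Probab. \textbf{41} (2013).

\bibitem[NR15]{NR} M. Novaga and B. Ruffini, \emph{Brunn--Minkowski inequality for the $1$-Riesz capacity and level set convexity for the $1/2$-Laplacian}, J. Convex Anal. \textbf{22} (2015).

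\bibitem[Pr\'e73]{Prekopa} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973).

\bibitem[SZ25]{SZ} S. Sadovsky and G. Zhang, \emph{Brunn--Minkowski and reverse isoperimetric inequalities for dual quermassintegrals}, Adv. Math. (2025).

\bibitem[San04]{Santalo} L. A. Santal\'o, \emph{Integral geometry and geometric probability}, 2nd ed., Cambridge University Press, 2004.

\bibitem[SW18]{SW} A. Saumard and J. A. Wellner, \emph{Efron's monotonicity property for measures on $\RR^2$}, J. Multivariate Anal. \textbf{166} (2018).

\bibitem[Sch14]{Schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[Sch38]{Schoenberg} I. J. Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. \textbf{44} (1938).

\bibitem[XYZZ23]{XYZZ} D. Xi, D. Yang, G. Zhang and Y. Zhao, \emph{The $L_p$ chord Minkowski problem}, Adv. Nonlinear Stud. \textbf{23} (2023).

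\end{thebibliography}

\end{document}
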